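\documentclass[10pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{maincor}[main]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\TopO}{\mathrm{Top}/\mathrm{O}}
\newcommand{\topo}{\mathit{top}/\mathit{o}}
\newcommand{\tmf}{\mathit{tmf}}

\title{Positive Ricci curvature and the stable homotopy theory\\ of exotic spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

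\begin{abstract}
The groups of homotopy spheres are the homotopy groups of a spectrum, and so they form a module over the stable homotopy ring of spheres. We prove that the homotopy spheres with a core metric of positive Ricci curvature form a submodule. Equivalently, the existence of such a metric is characterized by the vanishing of an invariant induced by a map of spectra. The geometric result behind this is a connected sum construction for positive Ricci curvature along framed immersions with multiple points of any order.
\end{abstract}

{\small\tableofcontents}

\section{Introduction}

A string structure on a manifold $M$ can be regarded as a spin structure on the free loop space $LM$, and Waldorf has made this into an equivalence of categories \cite{waldorf}. One of his motivations is the conjecture of H\"ohn and Stolz \cite{stolz96}. Its heuristic is that positive Ricci curvature on $M$ behaves like positive scalar curvature on $LM$, so that the index of the Dirac operator on $LM$, the Witten genus, should vanish. Behind the conjecture stands a wider expectation: that the existence of metrics of positive Ricci curvature is governed by stable homotopy theory.

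For scalar curvature this expectation is a theorem. In particular, a homotopy sphere of dimension at least five has positive scalar curvature if and only if its $\alpha$-invariant vanishes \cite{hitchin,stolz92}. Stable homotopy theory enters because positive scalar curvature survives products with arbitrary closed manifolds and surgeries of codimension at least three. Neither tool is available in this generality for Ricci curvature. In this article we show that on homotopy spheres the problem is nevertheless a stable one, for the class of metrics that is used in connected sums.

\subsubsection*{Deficits of the Witten genus}

On a homotopy sphere only the refined Witten genus, with values in $\pi_*\tmf$, can be non-zero, and it is not an obstruction. Wraith has constructed metrics of positive Ricci curvature on all homotopy spheres that bound parallelizable manifolds, and on boundaries of plumbings of two disc bundles over spheres \cite{wraith}. By work of Frank \cite{frank} the latter include the exotic 8-sphere and the 10-spheres of order three, which are detected by $\tmf$. Recently, these spheres and infinitely many others have even been given positive sectional curvature \cite{gg1,gg2,hly,lly,even}. Every homotopy sphere of dimension at least seven has positive Bakry--\'Emery Ricci curvature \cite{li}.

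These results concern particular families of spheres, or a weaker curvature condition. They do not tell whether \emph{any} invariant of stable homotopy theory can describe the homotopy spheres of positive Ricci curvature.

\subsubsection*{Core metrics and stable homotopy}

A \emph{core metric} on a closed manifold is a metric of positive Ricci curvature on the complement of a disc, with round and convex boundary (Definition \ref{def:core}). The notion is due to Burdick \cite{burdick} and goes back to Perelman \cite{perelman}. A manifold with a core metric has positive Ricci curvature, and Wraith's plumbing examples have core metrics \cite{reiser}.

Let $\Theta_n$ be the group of oriented homotopy $n$-spheres \cite{km}. For $n\geq 5$ we have $\Theta_n=\pi_n(\TopO)$, and the Whitney sum makes $\TopO$ the infinite loop space of a spectrum $\topo$ \cite{bv,may}. Thus there are products
\begin{equation}\label{eq:module}
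\Theta_m\otimes\pi_k^s\to\Theta_{m+k}:\ \Sigma\otimes y\mapsto \Sigma\cdot y
\end{equation}
for all $m\geq5$ and $k\geq0$. If $y$ desuspends to $\pi_{m+k}(S^m)$, this is Bredon's pairing \cite{bredon}. The kernel of any invariant induced by a map of spectra out of $\topo$ is closed under the products \eqref{eq:module}.

\subsubsection*{Results}

We denote by $\Theta_n^{core}\subseteq\Theta_n$ the set of homotopy spheres that admit a core metric.

\begin{main}\label{th:main}
The sets $\Theta^{core}_n$, $n\geq5$, form a $\pi_*^s$-submodule of $\Theta_*$. In particular, if $\Sigma$ has a core metric, then $\Sigma\cdot y$ has positive Ricci curvature for every $k$ and every $y\in\pi_k^s$.
\end{main}

There is no restriction on the degree or on the sphere of origin of $y$. This is exactly what is needed for the following reformulation.

\begin{maincor}\label{co:spectrum}
There is a map of spectra $\varrho:\topo\to E$ such that a homotopy sphere $\Sigma$ of dimension $n\geq5$ has a core metric if and only if $\varrho_*(\Sigma)=0$ in $\pi_nE$.
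\end{maincor}

As an illustration, we describe what a single exotic sphere generates at the prime three.

\begin{maincor}\label{co:witten}
Let $\Sigma\in\Theta_{10}$ have order three, and let $y\in\pi^s_k$ be a class such that $\beta_1y$ is detected by $\tmf$. Then $\Sigma\cdot y$ has a core metric and non-zero refined Witten genus. Such spheres exist in all dimensions congruent to $20$, $30$ or $40$ modulo $72$.
\end{maincor}

These results fall short of the problems from which we started. They do not decide the H\"ohn--Stolz conjecture, and they do not decide whether every homotopy sphere with vanishing $\alpha$-invariant has positive Ricci curvature. The spectrum $E$ is obtained formally from Theorem \ref{th:main}, and we do not identify it. What the theorem does is to reduce the existence of core metrics on $\ker\alpha$ to a set of module generators.

\subsubsection*{Method of proof and organization of the paper}

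We represent $y$ by a framed immersion $Y$ of codimension $m$ in $S^n$, where $n=m+k$, and replace each normal disc by the punctured sphere $\Sigma$. At a $j$-fold point of $Y$ the result is locally a product of $j$ copies of $\Sigma$. Section \ref{sec:insertion} shows that this produces the spheres $\Sigma\cdot y$. The multiple points cannot be avoided when $y$ does not desuspend.

A core metric has a definite volume deficit. It can therefore be inserted along $Y$ only if the ambient metric is collapsed there. We start with a metric on $S^n$ that is collapsed along a family of 2-spheres (Section \ref{sec:necks}), and pass the collapse on in two steps (Section \ref{sec:metric}). First we shrink the 2-spheres further, in exchange for a small cone angle along each branch of an immersed manifold $H\supseteq Y$ that is a union of these spheres. Then each branch uses its own cone angle to accommodate $\Sigma$, at a scale far below that of the 2-spheres. The local models (Section \ref{sec:models}) satisfy curvature inequalities that are \emph{additive} under products, and this takes care of the multiple points. Section \ref{sec:proof} collects the results.

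Several ingredients are borrowed. The use of a shrinking $S^2$-factor to create cone angles is an idea of Hupp, Naber and Wang \cite{hnw}, who apply it at points. The neck of Lemma \ref{lem:neck} follows Perelman \cite{perelman} and the slow variation of cross-sections in \cite{cn,bns}. The description of immersions by configuration spaces is due to Koschorke and Sanderson \cite{kosa}.

\section{Core metrics and necks}\label{sec:necks}

\subsection{Core metrics}

Principal curvatures of a boundary refer to the outward normal, and are positive for a Euclidean ball.

\begin{definition}\label{def:core}
A core metric on a closed, connected, oriented manifold $N^m$ consists of an orientation-preserving embedding $\iota:D^m\to N$ and a metric of positive Ricci curvature on the complement of the open disc, such that the boundary has positive principal curvatures and $\iota$ pulls the boundary metric back to a multiple of the standard metric of $S^{m-1}$.
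\end{definition}

We use Perelman's gluing theorem \cite{perelman}; see \cite{bww} for a detailed proof. Suppose that two manifolds of positive Ricci curvature are glued by an isometry of compact boundary components, and that the sum of the second fundamental forms is positive definite. Then the metric can be smoothed in an arbitrarily small neighbourhood of the seam, keeping the Ricci curvature positive.

\begin{lemma}\label{lem:neck}
Let $L$ be a closed connected manifold of dimension $l\geq2$, and let $\kappa>0$. Let $\gamma_\tau$, $\tau\in[0,1]$, be a smooth path of metrics of constant volume with $\Ric>(l-1)\kappa^2\gamma_\tau$. Then, for some $\epsilon>0$, there is a metric of positive Ricci curvature on $L\times[0,1]$ with boundary metrics $\gamma_0$ and $\epsilon^2\gamma_1$, whose principal curvatures are greater than $\kappa$ at $L\times 0$ and greater than $-2\kappa/\epsilon$ at $L\times1$.
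\end{lemma}

\begin{proof}
By Moser's theorem we may assume, after an isotopy, that all $\gamma_\tau$ have the same volume form. Choose $\kappa'\in(\kappa,2\kappa)$ for which the hypothesis still holds. For a large number $D$ we put $\beta=D^{-3/2}$ and consider
\[
\dd\rho^2+h^2\gamma_{\tau(\rho)},\qquad h=(\kappa'\rho)^{1-\beta},\qquad \tau(\rho)=-D^{-1}\log(\kappa'\rho)\in[0,1].
\]
As $D\to\infty$, the ratio $h/(\kappa'\rho)$ tends to $1$ uniformly. The shape operator of a slice is $(1-\beta)\rho^{-1}+A$, where $A$ is trace-free and $|A|=O(D^{-1}\rho^{-1})$. For a unit vector $X$ tangent to $L$, the Riccati, Codazzi and Gauss equations give
\[
\rho^2\Ric(\partial_\rho,\partial_\rho)=l\beta(1-\beta)-O(D^{-2}),\qquad
\rho^2\Ric(\partial_\rho,X)=O(D^{-1}),\qquad
\rho^2\Ric(X,X)\geq c_0-o(1),
\]
with $c_0>0$ independent of $D$. Since $\beta\gg D^{-2}$, the Ricci tensor is positive for large $D$. The boundary conditions hold with $\epsilon$ the value of $h$ at $\tau=1$.
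\end{proof}

\begin{corollary}\label{co:criterion}
Suppose the complement of an open disc in $N$ has a metric of positive Ricci curvature with totally geodesic boundary. If the boundary metric is joined to the standard metric through metrics of positive Ricci curvature, then $N$ has a core metric.
\end{corollary}

\begin{proof}
A small conformal change that is trivial on the boundary makes all principal curvatures greater than some $\nu>0$. We rescale the path to constant volume, with $\gamma_0$ round and $\gamma_1$ the boundary metric, and apply Lemma \ref{lem:neck} with a small $\kappa<\nu/2$. The given manifold, scaled by $\epsilon$, can then be glued to $L\times1$.
\end{proof}

\subsection{Thin spheres}\label{sec:thin}

Let $n\geq 7$ and $d=n-2$. We write the points of $S^n$ as $(u\sin s,u'\cos s)$ with $u\in S^{d-1}$, $u'\in S^2$ and $s\in[0,\pi/2]$. For $0<t<1/2$ let $w_t$ be a smooth concave function with $w_t=t$ on $[0,\pi/4]$ and $w_t(s)=\pi/2-s$ near $\pi/2$. The metric
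\begin{equation}\label{eq:thin}
\dd s^2+\sin^2\! s\; g_{S^{d-1}}+w_t(s)^2g_{S^2}
\end{equation}
is smooth. It has positive Ricci curvature by the formulas for doubly warped products, because both warping functions are concave, one is increasing and the other is non-increasing.

The equator $u_1=0$ is totally geodesic and carries a metric of the same form. Convex combinations of $w_t$ and $\cos s$ join that metric to the standard one through metrics of positive Ricci curvature. The open hemisphere $u_1>0$ contains the Riemannian product
\[
(B\times S^2,\ g_0+t^2g_{S^2}),\qquad B=\{s<\pi/4,\ u_1\sin s>0\}\subseteq S^d,
\]
where $g_0$ is the unit round metric. Note that $(B,g_0)$ does not depend on $t$. All later modifications take place in a compact subset of $B\times S^2$.

\section{Local models}\label{sec:models}

We fix integers $n\geq m\geq7$ and put $c=m-2\geq5$. We also fix a non-increasing smooth function $\vartheta$ with $\vartheta=1$ on $[0,1]$ and $\vartheta=0$ on $[2,\infty)$.

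\subsection{Additive curvature inequalities}

For a metric $g$ and functions $\varphi,\psi$ on a manifold of any dimension, we define
\begin{equation}\label{eq:qT}
q=-\Delta\varphi-2n\big(|\dd\varphi|^2+|\dd\psi|^2\big),\qquad
T=\Ric_g-\Hess\big(2\psi+(n-2)\varphi\big)+q\,g,
\end{equation}
where $\Delta$ is the trace of the Hessian. When we speak of a \emph{pair} $(g,\varphi)$, we take $\psi$ to be constant. A pair is \emph{positive} if $q>0$ and $T>0$.

\begin{lemma}\label{lem:additive}
\begin{enumerate}
\item[(i)] For a pair on an $n$-manifold we have $\Ric(e^{2\varphi}g)\geq T$.
\item[(ii)] For a triple on an $(n-2)$-manifold $X$, the Ricci tensor of $e^{2\varphi}(g+t^2e^{2\psi}g_{S^2})$ on $X\times S^2$ has no mixed terms. It is at least $T$ on $TX$, and at least $(t^{-2}e^{-2\psi}-\Delta\psi+q)\,t^2e^{2\psi}g_{S^2}$ on $TS^2$.
\item[(iii)] For a Riemannian product of triples, with $\varphi=\sum\varphi_i$ and $\psi=\sum\psi_i$, we have
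\[
q=\sum_i q_i,\qquad T=\bigoplus_i\Big(T_i+\sum_{l\neq i}q_l\,g_i\Big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
In dimension $n$, a conformal change by $e^{2\varphi}$ adds
\[
-(n-2)(\Hess\varphi-\dd\varphi^2)-\big(\Delta\varphi+(n-2)|\dd\varphi|^2\big)g
\]
to the Ricci tensor. This gives (i). The warped product in (ii) has Ricci tensor $\Ric_g-2\Hess\psi-2\,\dd\psi^2$ on the base, and Ricci curvature $t^{-2}e^{-2\psi}-\Delta\psi-2|\dd\psi|^2$ on the fibre. On the fibre, the Hessian of $\varphi$ is $\langle\dd\psi,\dd\varphi\rangle$ times the metric. Thus (ii) follows from the conformal formula and the Cauchy--Schwarz inequality. In (iii) the differentials belonging to different factors are orthogonal.
\end{proof}

On $\R^c$ we consider metrics $g_F=\dd r^2+F(r)^2g_{S^{c-1}}$. Their Ricci curvatures in the radial and the spherical directions are
\begin{equation}\label{eq:ricF}
-(c-1)\frac{F''}{F}\qquad\text{and}\qquad -\frac{F''}{F}+(c-2)\frac{1-F'^2}{F^2}.
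\end{equation}
A radial function $\varphi$ has Hessian eigenvalues $\varphi''$ and $\varphi'F'/F$. All our functions $F$ satisfy $rF'/F\geq1/2$. Since $c\geq5$, a non-increasing radial function then satisfies
\begin{equation}\label{eq:flux}
-\Delta\varphi\ \geq\ r^{-2}\,(-r^2\varphi')'.
\end{equation}

\subsection{Cone tips that accommodate a core}

\begin{proposition}\label{prop:tip}
Let $N^m$ have a core metric, and let $\theta>0$ be small, depending only on $n$. There are $a\in(0,1/10)$ and a smooth, radial, positive pair $(g_{F_*},\varphi_*)$ on $\R^c$, with $F_*(r)=r$ near $0$ and $ar\leq F_*\leq r$, such that the following hold.
\begin{enumerate}
\item[(i)] For $r\geq1$ we have $F_*=a(r+r^{1/2})$ and $\varphi_*=\theta r^{-1/2}$.
\item[(ii)] On $Z=\R^m\# N$ there is a positive pair $(g_Z,\varphi_Z)$ that agrees, outside a compact subset of the ball of radius $2$, with the product pair $(g_{F_*}+|\dd z|^2,\varphi_*)$ on $\R^c\times\R^2$.
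\end{enumerate}
The same pair $(g_{F_*},\varphi_*)$ can be used for finitely many manifolds $N$.
\end{proposition}

\begin{proof}
\emph{The radial pair.} Fix a smooth concave function $f$ with $f=5r/2$ on $[0,1/4]$, with $f''<0$ on $[1/2,\infty)$, and with $f=r+r^{1/2}$ on $[1,\infty)$. Let $M(u,u')$ be a regularized minimum: it is smooth, concave, non-decreasing, homogeneous of degree one, and equal to $\min(u,u')$ unless $1/2<u/u'<2$. For small $a,\eta,A>0$, to be chosen in this order, we put
\[
F_*(r)=M\big(r,\ af(r)+A\,\vartheta(2r)\,r^{1-\eta}\big).
\]
If $A$ is small enough, then $F_*$ is concave and equals $r$ near $0$. It satisfies $1/2\leq rF_*'/F_*\leq1$ everywhere, and
\begin{equation}\label{eq:slow}
rF_*'/F_*\geq1-\eta\quad\text{on }[0,1/4].
\end{equation}
On $[1/2,\infty)$ we have $-F_*''/F_*\geq c_1r^{-5/2}$, with $c_1>0$ universal.

Let $v$ be a function with $v=\mathrm{const}-r^2$ on $[0,1/2]$, with $v=r^{-1/2}$ on $[1,\infty)$, and with $(-r^2v')'>0$ for $r>0$. We put $\varphi_*=\theta v$. By \eqref{eq:flux}, $q>0$ for small $\theta$. On $[0,1/2]$ we have $\Ric\geq0$ and $\Hess\varphi_*\leq0$. On $[1/2,\infty)$ we have $\Ric\geq c_1r^{-5/2}$ and $|\Hess\varphi_*|=O(\theta r^{-5/2})$. Hence the pair is positive. So is the product pair on $\R^c\times\R^2$, whose metric we denote by $g$.

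\emph{Creating a maximum.} For small $\rho_1$ there is a radial function $b$ on $\R^2$, supported in the unit disc, with $b=\mathrm{const}-|z|^2$ for $|z|\leq\rho_1$, with $|b|+|\dd b|=O(\rho_1)$, and with $\Hess b\leq O(\rho_1)$. We put
\[
\varphi_1=\varphi_*+\theta\,\vartheta(4r)\,b(z).
\]
For $r\leq1/2$ we have $\Hess\varphi_1\leq O(\theta\rho_1)$, $\Delta\varphi_1\leq-5\theta$ and $|\dd\varphi_1|\leq2\theta$. These bounds are uniform in $a,\eta,A$, because $F_*'/F_*\leq1/r$. Thus $(g,\varphi_1)$ is positive if $\rho_1\leq 1/4$ and $\theta$ are small, depending only on $n$. Put $\rho^2=r^2+|z|^2$. On the ball $\rho\leq\rho_1$ we have $\varphi_1=\mathrm{const}-\theta\rho^2$, and $\rho^2$ is a convex function.

\emph{Moving the function into the metric.} Fix $0<\rho_0<\rho_2<\rho_1$. Let $\Lambda$ be a smooth convex function that is constant on $[0,\rho_2^2]$, has $\Lambda'>0$ beyond this interval, and is the identity near $\rho_1^2$. On the ball $\rho\leq\rho_1$ we put $w=\theta(\Lambda(\rho^2)-\rho^2)$, and we replace our pair by $(e^{2w}g,\varphi_2)$, where
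\[
\varphi_2=\varphi_1-w=\mathrm{const}-\theta\Lambda(\rho^2).
\]
The new pair has
\begin{align*}
T&=\Ric_g-(m-2)\Hess\varphi_1-(n-m)\Hess\varphi_2-(\Delta\varphi_1)g+O(\theta^2)\ \geq\ (5\theta-O(\theta^2))\,g,\\
e^{2w}q&\geq\Lambda'(\rho^2)\,(5\theta-O(\theta^2)),
\end{align*}
where Hessians and Laplacians on the right refer to $g$. So $T>0$ everywhere, and $q>0$ for $\rho>\rho_2$. On the ball $\rho\leq\rho_2$, the function $\varphi_2$ is constant, the metric $e^{2w}g$ has positive Ricci curvature, and $w=\mathrm{const}-\theta\rho^2$.

\emph{Inserting the core.} In this paragraph we rescale the metric so that $w=0$ on the sphere $L=\{\rho=\rho_0\}$. With respect to $g$, the principal curvatures of this sphere are $1/\rho_0$ and $rF_*'/(\rho_0F_*)$. With respect to $e^{2w}g$, they are therefore at most
\[
\kappa=(1-2\theta\rho_0^2)/\rho_0.
\]
Now replace $F_*$ by $(1-\tau)F_*+\tau r$. These functions are concave and satisfy \eqref{eq:slow}, and the corresponding metrics on $\R^c\times\R^2$ have non-negative sectional curvature. By the Gauss equation, they induce metrics on $L$ of sectional curvature at least $(1-\eta)^2/\rho_0^2$. The volume of $L$ is non-decreasing in $\tau$. Scaling down to constant volume, we obtain a path $\gamma_\tau$ to which Lemma \ref{lem:neck} applies, provided that $\eta<2\theta\rho_0^2$.

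The metric $\gamma_1$ is a standard round metric, of some radius $b_1$. As $A\to0$, the function $F_*$ converges to $5ar/2$ on $[0,1/4]$. Comparing volumes, we get
\[
b_1\leq\rho_0\,(3a)^{(c-1)/(m-1)}
\]
for small $A$. Let $\nu>0$ be a lower bound for the principal curvatures of the core metric, scaled to boundary radius one. We choose $a$ so small that $b_1<\nu\rho_0/2$, whence $\nu/b_1>2\kappa$. We remove the ball $\rho<\rho_0$, glue in the neck of Lemma \ref{lem:neck} along $L\times0$, and glue the core, scaled to boundary radius $\epsilon b_1$, to $L\times1$. Perelman's theorem applies at both seams.

We have obtained a pair on $Z$ with $T>0$ and $q\geq0$, where $q$ vanishes only on the compact domain on which the function is constant. Choose a function supported near this domain whose Laplacian is negative on it; such a function is obtained by solving a Dirichlet problem on a slightly larger domain and cutting off. Adding a small multiple of it makes the pair positive. The manifold $N$ has entered the choice of $F_*$ only through $\nu$.
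\end{proof}

\subsection{Profiles}

Next we connect a small copy of the tip to Euclidean space. Here the function $\psi$, which will control the size of the 2-spheres, compensates for the change of the cone angle.

\begin{proposition}\label{prop:profile}
Let $\theta$ be small, depending only on $n$, and fix $(F_*,\varphi_*)$ as above. There are constants $C$ and $R$, and smooth radial triples $(g_{F_\lambda},\varphi_\lambda,\psi)$ on $\R^c$ for all small $\lambda>0$, with the following properties.
\begin{enumerate}
\item[(i)] The function $\psi$ is independent of $\lambda$ and constant near $0$. For $r\geq R$ we have $F_\lambda=r$ and $2\psi+(n-2)\varphi_\lambda=0$. For $r\geq2R$, the function $\varphi_\lambda$ is a positive multiple of $r^{-1/2}$.
\item[(ii)] We have $q\geq\varpi/C$ and $T\geq(\varpi/C)\,g_{F_\lambda}$, where $\varpi(r)=(r+\lambda)^{-3/2}(1+r)^{-1}$.
\item[(iii)] We have $r/C\leq F_\lambda\leq r$. For $j\geq1$, the Cartesian derivatives of order $j$ of $g_{F_\lambda}$, $\varphi_\lambda$ and $\psi$ are $O((r+\lambda)^{-j})$, uniformly in $\lambda$.
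\item[(iv)] As $\lambda\to0$, the triples converge smoothly on compact subsets of $\R^c\setminus 0$ to a triple $(g_{F_0},\varphi_0,\psi)$. After rescaling lengths by $1/\lambda$ and subtracting constants, they converge smoothly on compact subsets of $\R^c$ to the pair $(g_{F_*},\varphi_*)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We describe $\varphi$ by $\sigma=-r\varphi'$, and normalize it to vanish at infinity. We will always have $|\psi'|\leq\frac{n-2}2|\varphi'|$. Put $\epsilon=1/(4n^3)$. Then \eqref{eq:flux} shows that
\begin{equation}\label{eq:sigma}
0<\sigma\leq\epsilon\ \text{ and }\ r\sigma'\geq-\sigma/2\qquad\text{imply}\qquad q\geq\sigma/(4r^2).
\end{equation}

We first construct the limit triple. Suppose that $F=r\,e^{\chi(\log r)}$ with $\chi\leq0$ and $|\chi'|,|\chi''|\leq\eta_1$. If $\eta_1=\eta_1(n)$ is small, then \eqref{eq:ricF} gives $\Ric\geq-\epsilon/(8r^2)$. For $r_1=r_1(n)$ small and $R$ large, there is such a function $F_0$ with
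\[
F_0=a(r-r^{3/2})\ \text{ on }(0,3r_1],\qquad F_0=r\ \text{ on }[R,\infty).
\]
On $(0,3r_1]$ it has $\Ric\geq\frac34r^{-3/2}$. We choose $\sigma$ satisfying the hypotheses of \eqref{eq:sigma}, with $\sigma=\theta r^{1/2}/2$ on $(0,2r_1]$, with $\sigma=\epsilon$ on $[3r_1,R]$, and with $\sigma$ a multiple of $r^{-1/2}$ on $[2R,\infty)$. This defines $\varphi_0$. We define $\psi$ by
\[
\psi'=-\tfrac{n-2}{2}\,\big(1-\vartheta(r/r_1)\big)\,\varphi_0',\qquad \psi(\infty)=0.
\]
For $r\geq2r_1$ the Hessian term in \eqref{eq:qT} vanishes, and so $T\geq q/2$. For $r\leq2r_1$ the Hessian term is $O(\theta r^{-3/2})$, which is dominated by the Ricci curvature if $\theta$ is small. Thus (ii) holds for $\lambda=0$.

For $\lambda>0$ and $r\leq r_1/2$ we put, up to an additive constant in $\varphi_\lambda$,
\begin{align*}
F_\lambda(r)&=\lambda F_*(r/\lambda)-\big(1-\vartheta(r/\lambda)\big)\,a\,r^{3/2},\\
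\varphi_\lambda(r)&=\varphi_*(r/\lambda)-\big(1-\vartheta(r/\lambda)\big)\,\theta\,r^{1/2}.
\end{align*}
On $[r_1/2,r_1]$ these expressions converge smoothly to $F_0$ and $\varphi_0$. We interpolate there with a fixed cutoff function, and keep $F_0$ and $\varphi_0$ for $r\geq r_1$. Properties (i), (iii) and (iv) follow from the formulas.

By (iv), the inequalities in (ii) hold for small $\lambda$ on $[r_1/2,\infty)$, and also on $[0,2\lambda]$, where $q$ and $T$ are bounded below by a positive multiple of $\lambda^{-2}$. On $[2\lambda,r_1/2]$ we have
\[
F_\lambda=ar\big(1+(\lambda/r)^{1/2}-r^{1/2}\big),\qquad \sigma=\tfrac12\theta r^2\omega,\qquad\text{where }\ \omega=r^{-2}\big((\lambda/r)^{1/2}+r^{1/2}\big).
\]
Here $\Ric\geq\omega/8$ by \eqref{eq:ricF}, $q\geq\theta\omega/8$ by \eqref{eq:sigma}, and $|\Hess\varphi_\lambda|=O(\theta\omega)$. This proves (ii).
\end{proof}

\section{Connected sums along framed immersions}\label{sec:insertion}

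\subsection{The construction}

A \emph{framed immersion} of codimension $m$ in $X$ is an immersion $Y\times D^m\to X$ of codimension zero, where $Y$ is closed and $D^m$ is a small disc. Each preimage of a point $p\in X$ is called a \emph{branch} at $p$. It determines a \emph{normal coordinate} $u_i$, which is an $\R^m$-valued function defined near $p$. We say that the branch \emph{passes through} $p$ if $u_i(p)=0$. We always assume that $Y\times0$ is self-transverse. After shrinking the disc, the normal coordinates of all branches at a point then form a submersion $(u_1,\dots,u_j)$ to $(\R^m)^j$.

Let $Z=\R^m\# N$, with the connected sum taken inside the ball of radius $2$. Choose a smooth map $\pi:Z\to\R^m$ that is the identity outside a compact subset of this ball and maps the inside into the ball. For small $\ell>0$ we replace a neighbourhood $U$ of $p$ by the fibre product
\[
\{(p',\zeta_1,\dots,\zeta_j)\in U\times Z^j\ :\ u_i(p')=\ell\,\pi(\zeta_i)\text{ for all }i\}.
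\]
Branches with $|u_i|>2\ell$ do not affect it. Hence these fibre products glue to a smooth manifold $P(Y,N)$ with a map $\Pi$ to $X$. Locally, $P(Y,N)$ is an open subset of $Z^j\times\R^{n-jm}$. By Ehresmann's theorem, its diffeomorphism type is unchanged when $\ell$, $\pi$ or the self-transverse framed immersion are deformed.

\subsection{Making the branches orthogonal}\label{sec:orth}

We call a list of covectors \emph{$\delta$-orthonormal} if its Gram matrix is within $\delta$ of the identity. We need to arrange this for normal coordinates in two situations, which we treat together.

In the first, $Y$ is a framed immersion in $X$ with normal coordinates $z_i$, and we put $H=\emptyset$. In the second, $H$ is a framed immersion with normal coordinates $x_l$, and $Y$ is a framed submanifold of $H$, so that its normal coordinates in $X$ have the form $(x_i,z_i)$. For $p$ in the image of $Y$, we consider the list of the covectors $\dd x_l$ and $\dd z_i$ of all branches of $H$ and $Y$ that pass through $p$. We assume that it is linearly independent.

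Suppose we are given inner products $k_p$ on the spaces $T_pX$. They are to be smooth along each multiple point stratum of $H$, including the complement of its image, and the $\dd x_l$ of the branches through $p$ are to be orthonormal. In place of continuity we require a constant $C_0$ with the following property, for every choice of $Y$:
\begin{itemize}
\item[$(*)$] If $0<\delta\leq1$ and the list at $p$ is $\delta$-orthonormal, then the lists at all nearby points of $Y$ are $C_0\delta$-orthonormal.
\end{itemize}

\begin{lemma}\label{lem:orth}
For every $\delta>0$ there is an ambient isotopy, supported near $Y$ and preserving $H$ and the germs of its normal coordinates, that moves $Y$ to a position in which all lists are $\delta$-orthonormal.
\end{lemma}

\begin{proof}
We stratify the image of $Y$ by the numbers of branches of $H$ and of $Y$ passing through a point. We argue by downward induction on the sum of these numbers. Suppose that the lists can be made $\delta'$-orthonormal on all strata deeper than $S$, for any $\delta'>0$. By $(*)$ they are then $C_0\delta'$-orthonormal on $S$ outside a compact set.

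Along $S$, we subtract from the $\dd z_i$ their orthogonal projections to the span of the $\dd x_l$, and orthonormalize by polar decomposition. This is the end point of a canonical path of linear maps $(x,z)\mapsto(x,A_\tau z+B_\tau x)$ that starts at the identity. The path is equivariant under permutations of the branches, and it keeps nearly orthonormal lists nearly orthonormal, up to a bounded factor. We multiply $\tau$ by a compactly supported function on $S$ that equals one on the compact set above.

By means of a tubular projection onto $S$, the path defines a time-dependent vector field near $S$ that vanishes on $S$ and annihilates the $x_l$. We cut it off so that its support misses the deeper strata and all other branches of $H$. Pulling $Y$ back by its flow makes the lists $\delta$-orthonormal on $S$, if $\delta'$ was small enough.
\end{proof}

\subsection{The smooth structure}

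Bordism classes of framed immersions of codimension $m$ in $\R^n$ form the group $\pi_n(QS^m)=\pi^s_{n-m}$. We use the following description \cite{kosa}. An immersion defines a map from $S^n$ to the configuration space model of $QS^m$, which sends $p$ to the set of its branches, labelled by their normal coordinates in $S^m=D^m/\partial D^m$. This gives a bijection between bordism classes and homotopy classes. The ordered configuration spaces of $\R^\infty$ in this model may be replaced by any coefficient system of contractible spaces with free actions of the symmetric groups \cite{cmt}.

\begin{proposition}\label{prop:class}
Let $\Sigma$ be a homotopy $m$-sphere and $n=m+k$. For a framed immersion $Y$ of codimension $m$ in $\R^n\subseteq S^n$, the manifold $P(Y,\Sigma)$ is a homotopy sphere. Its class in $\Theta_n$ depends only on the bordism class of $Y$, and the classes so obtained are the elements $\Sigma\cdot y$ with $y\in\pi_k^s$.
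\end{proposition}

\begin{proof}
Since $\Sigma$ is a twisted sphere, we can take $\pi$ to be a smooth homeomorphism: we cone off the gluing diffeomorphism, using a radial function that is flat at the origin. Then $\Pi$ is a homeomorphism, and $P(Y,\Sigma)$ is a smoothing of $S^n$.

Given Riemannian metrics on both sides, a smoothing $\Pi$ of $\R^n$ that is standard at infinity is classified \cite{kisi} by the map that sends $p$ to the germ of
\[
\exp_p^{-1}\circ\,\Pi\circ\exp_{\Pi^{-1}(p)}.
\]
An orthonormal trivialization of $T\R^n$ turns this into a based map $S^n\to\mathrm{Top}(n)/\mathrm{O}(n)$. In particular, a metric on $Z$ that is Euclidean outside the ball gives a map $f:S^m\to\mathrm{Top}(m)/\mathrm{O}(m)$ representing $\Sigma$.

By the usual induction over the multiple point strata, we may deform the normal coordinates and choose a metric on $\R^n$ that is locally a Riemannian product of the Euclidean factors $u_i/\ell$ with a remaining factor. Replacing each of these Euclidean factors by $Z$ gives a metric on $P(Y,\Sigma)$. Both exponential maps are then products. So the classifying map is
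\begin{equation}\label{eq:classifying}
p\ \mapsto\ \bigoplus_i\,(e_i)_*f\big(u_i(p)/\ell\big),
\end{equation}
where $e_i:\R^m\to\R^n$ are the mutually orthogonal normal frames of the branches at $p$.

Let $\mathcal C$ be the space of finite sets of mutually orthogonal $m$-frames in $\R^\infty$ with labels in $S^m$, where a frame is discarded if its label is the base point. Stiefel manifolds of $\R^\infty$ are contractible, and permutations act freely on them. Hence $\mathcal C$ is a configuration space model as above. Moreover, the linear isometries operad acts on $\mathcal C$, and the map from the free algebra on $S^m$ to $\mathcal C$ is an equivalence. The formula \eqref{eq:classifying} defines a map $\mathcal C\to\TopO$ of algebras over this operad, whose action on $\TopO$ is the Whitney sum structure \cite{bv,may}. Thus $\mathcal C\to\TopO$ is the infinite loop map $QS^m\to\TopO$ that extends $f$, and its image on $\pi_n$ is $\Sigma\cdot\pi_k^s$. The classifying map of $P(Y,\Sigma)$ is its composite with the map $S^n\to\mathcal C$ defined by $Y$.
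\end{proof}

\section{Ricci curvature along framed immersions}\label{sec:metric}

In this section we prove our main geometric result. Here $N$ need not be a homotopy sphere.

\begin{theorem}\label{th:insertion}
Let $n\geq m\geq7$, and let $N^m$ have a core metric. Every bordism class of framed immersions of codimension $m$ in $\R^n\subseteq S^n$ has a representative $Y$ such that $P(Y,N)$ has a core metric.
\end{theorem}

We fix the tip and the profiles of Propositions \ref{prop:tip} and \ref{prop:profile}. The remaining parameters are chosen in the following order: a tolerance $\delta$, an immersion $Y'$ in $B$, a scale $\mu$, the radius $t$ of the 2-spheres, the immersion $Y$, and finally $\lambda$.

\subsection{Creating cone angles}

The set $B$ of Section \ref{sec:thin} is diffeomorphic to $\R^{n-2}$. So the given class in $\pi^s_{n-m}$ is also represented by a framed immersion $Y'$ of codimension $c$ in $B$. We denote its normal coordinates by $x_l$, and put $r_l=|x_l|$.

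By Lemma \ref{lem:orth} with $H=\emptyset$, we may assume that at every point the $\dd x_l$ of all branches with $r_l\leq2\varsigma$ are $\delta$-orthonormal for $g_0$, where $\varsigma>0$ is small. In this subsection, $C$ denotes constants that depend only on $n$ and the profiles. Constants $C'$ may also depend on $Y'$ and $\delta$. Neither depends on $\mu$ or $\lambda$.

Orthonormality of given covectors is a convex condition on the dual metric. A partition of unity therefore yields a metric $\bar g$ on $B$ with $|\bar g-g_0|\leq C\delta$, for which these $\dd x_l$ are exactly orthonormal. For small $\mu$ we define
\[
g_\mu=(1-\xi)\,g_0+\xi\,\bar g,\qquad \xi=1-\prod_l\Big(1-\vartheta\big(r_l/(\mu R)\big)\Big).
\]
Here and below, sums and products run over the branches at a point, of which there are at most $n$. Let $g^\mu_\lambda$ be the metric $g_F$ on $\R^c$ with $F(r)=\mu F_\lambda(r/\mu)$. We define a triple on $B$ by
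\begin{equation}\label{eq:triple}
g=g_\mu+\sum_l x_l^*\big(g^\mu_\lambda-|\dd x|^2\big),\quad
\Phi=\sum_l\vartheta\Big(\frac{r_l}{\varsigma}\Big)\varphi_\lambda\Big(\frac{r_l}{\mu}\Big),\quad
\Psi=\sum_l\vartheta\Big(\frac{r_l}{\varsigma}\Big)\psi\Big(\frac{r_l}{\mu}\Big).
\end{equation}

\begin{proposition}\label{prop:cone}
If $\delta$, $\mu$ and $t$ are small enough, then the metric
\[
G_\lambda=e^{2\Phi}\,\widehat G_\lambda,\qquad \widehat G_\lambda=g+t^2e^{2\Psi}g_{S^2},
\]
on $B\times S^2$ has positive Ricci curvature for all small $\lambda$. It agrees with $g_0+t^2g_{S^2}$ outside a compact set.
\end{proposition}

\begin{proof}
We estimate the tensor $T$ of the triple \eqref{eq:triple}. Put $E_l=\mu^{-2}\varpi(r_l/\mu)$. For $r_l\leq2\mu R$ we have $E_l\geq\mu^{-2}/C$. For $r_l\geq\mu R$, the quantity $E_l$ is comparable to $\mu^{1/2}r_l^{-5/2}$. The terms of $\Phi$ and $\Psi$ with $r_l\geq\varsigma$ are at most $C'\mu^{1/2}$ in $C^2$.

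\emph{Case 1: $r_l<\mu R$ for some $l$.} Here $g_\mu=\bar g$. The map $(x_l)_l$ is a Riemannian submersion from $g$ to a product of copies of $(\R^c,g_\lambda^\mu)$. Its horizontal distribution and its fibre metrics are those of $\bar g$. By Proposition \ref{prop:profile} (iii), the O'Neill tensors are bounded by $C'$, and their covariant derivatives are bounded by $C'\sum_l(r_l+\mu\lambda)^{-1}$. The same bound holds for $|\dd\Phi|$ and $|\dd\Psi|$. Up to errors of this size, the Ricci tensor and the Hessians are thus pulled back from the product. Lemma \ref{lem:additive} (iii) and Proposition \ref{prop:profile} (ii) give
\[
T\ \geq\ \Big(C^{-1}\sum_lE_l-C'\sum_l(r_l+\mu\lambda)^{-1}\Big)\,g.
\]
If $r_l\leq\mu R$, then $(r_l+\mu\lambda)^{-1}\leq C\mu E_l$. For the other branches it is at most $1/(\mu R)$, and this is at most $C\mu\sum_lE_l$ in the present case. So $T>0$ for small $\mu$.

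\emph{Case 2: $r_l\geq\mu R$ for all $l$.} Here $g=g_\mu$, and the Hessian term of $T$ vanishes. For $r_l\leq\varsigma$, the Cartesian second derivatives and the squared first derivatives of $\varphi_\lambda(r_l/\mu)$ are at most $CE_l$. The failure of the $\dd x_l$ to be orthonormal therefore changes $q$ by at most $C\delta\sum_lE_l$.

Suppose first that $r_l\leq2\mu R$ for some $l$. In coordinates extending the $x_l$, the first derivatives of $g_\mu$ are at most $C\delta\mu^{-1}+C'$, and the second derivatives are at most $C\delta\mu^{-2}+C'\mu^{-1}$. Also $|\dd\Phi|\leq C\mu^{-1}$. Hence
\[
T\ \geq\ \Big((C^{-1}-C\delta)\sum_lE_l-C'\mu^{-1}\Big)\,g,
\]
which is positive if first $\delta$ and then $\mu$ is small.

Otherwise $g=g_0$ is round, and
\[
T\ \geq\ \Big(d-1+(C^{-1}-C\delta)\sum_lE_l-C'\sum_l\mu^{1/2}r_l^{-3/2}\Big)\,g.
\]
For any $r_*>0$ we have $\mu^{1/2}r_l^{-3/2}\leq Cr_*E_l+\mu^{1/2}r_*^{-3/2}$. Choosing $r_*$ and then $\mu$ small, we again obtain $T>0$.

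We now fix $\mu$. The same estimates, without the Ricci terms, bound $q$ from below independently of $\lambda$. The function $\Psi$ does not depend on $\lambda$. Its Laplacian is bounded independently of $\lambda$; in Case 1 this follows from the submersion formula, since $\psi$ is constant near $0$. By Lemma \ref{lem:additive} (ii), $G_\lambda$ has positive Ricci curvature for small $t$, uniformly in $\lambda$.
\end{proof}

\subsection{Inserting the cores}

We fix $\mu$ and $t$. Let $H=Y'\times S^2$, a framed immersion in $B\times S^2$ with normal coordinates $x_l$. Choose a chart $\R^2\subseteq S^2$ and a map $h:Y'\to\R^2$, and let $Y\subseteq H$ be the graph of $h$. Its normal coordinates are $u_i=(x_i,z_i)$, where $z_i$ is the coordinate of the chart minus the value of $h$ on the $i$-th branch.

By multijet transversality we may choose $h$ so that, on each multiple point manifold of $Y'$, the tuple of its values on the branches is transverse to all partial diagonals. Then $Y$ is self-transverse, and the independence assumption of Section \ref{sec:orth} holds. Since $Y$ is regularly homotopic to $Y'\times0$, it represents the given bordism class.

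For $p\in B\times S^2$, let $k_p$ be the inner product given by the formula for $\widehat G_\lambda$ with $\lambda=0$, where we omit from the sum defining $g$ the branches that pass through $p$. These inner products satisfy the requirements of Section \ref{sec:orth}. To verify $(*)$, note that at a nearby point some omitted terms reappear. Each of them changes the dual metric by a uniformly bounded amount, and only on the span of the components of the corresponding $\dd x_l$. That $\dd x_l$ no longer belongs to the list, and the covectors that do are nearly orthogonal to it.

We apply Lemma \ref{lem:orth} with a tolerance $\delta_1$, which will depend only on the local models. This moves $Y$ inside $H$, and we leave the metrics $G_\lambda$ as they are.

Put $\ell=\mu\lambda$ and form $P=P(Y,N)$ at the scale $\ell$. By Proposition \ref{prop:tip} (ii), the differences
\[
\Gamma=g_Z-\pi^*\big(g_{F_*}+|\dd z|^2\big),\qquad \phi=\varphi_Z-\pi^*\varphi_*
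\]
are supported in the compact part $K\subseteq Z$ that lies over the closed ball of radius $2$. Over $B\times S^2$ we define a pair on $P$ by
\begin{equation}\label{eq:final}
\widehat G'_\lambda=\Pi^*\widehat G_\lambda+\ell^2\sum_i\zeta_i^*\Gamma,\qquad
\Phi'=\Pi^*\Phi+\sum_i\zeta_i^*\phi .
\end{equation}

\begin{proposition}\label{prop:final}
If $\delta_1$ and then $\lambda$ are small enough, then $e^{2\Phi'}\widehat G'_\lambda$ is a Riemannian metric of positive Ricci curvature.
\end{proposition}

\begin{proof}
Where no $\zeta_i$ lies in $K$, the metric is $G_\lambda$. Consider a sequence $\lambda\to0$ and points $p_\lambda\in P$ at which some $\zeta_i$ lies in $K$. It suffices to show that, along a subsequence, $\widehat G'_\lambda$ is positive definite at $p_\lambda$ and the pair \eqref{eq:final} has $T>0$ there. Then Lemma \ref{lem:additive} (i) applies.

We may assume that $\Pi(p_\lambda)$ converges to a point $p$ in the image of $Y$. Let $J$ be the set of branches of $H$ that pass through $p$, and $I\subseteq J$ the set of branches of $Y$ that do. We complete $(x_l)_{l\in J}$ and $(z_i)_{i\in I}$ to a coordinate system, using functions whose differentials at $p$ are $k_p$-orthonormal and orthogonal to the others. We rescale the coordinates and all lengths by $1/\ell$, and subtract a constant from $\Phi'$. After passing to a subsequence, each of $x_l(p_\lambda)/\ell$ and $z_i(p_\lambda)/\ell$ converges or tends to infinity, and the bounded sequences $\zeta_i(p_\lambda)$ converge in $Z$.

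We determine the limit of the rescaled pairs near $p_\lambda$. The tensors $g_\mu$ and $t^2e^{2\Psi}g_{S^2}$ are fixed and smooth, so they become constant. The same holds for the terms of \eqref{eq:triple} with $l\notin J$, by Proposition \ref{prop:profile} (iv). Together, these contributions to the metric give $k_p$. For $l\in J$ there are three possibilities.
\begin{itemize}
\item If $x_l(p_\lambda)/\ell$ tends to infinity, then by Proposition \ref{prop:profile} (iii) the profile subconverges to a metric with constant coefficients and a constant function.
\item If $l\in I$ and $u_l(p_\lambda)/\ell$ is bounded, then the profile and the additional terms in \eqref{eq:final} produce the pair $(g_Z,\varphi_Z)$.
\item In the remaining cases the profile converges to $(g_{F_*},\varphi_*)$.
\end{itemize}

If the list of covectors at $p$ were exactly orthonormal, the limit would thus be a Riemannian product of copies of $(g_Z,\varphi_Z)$, copies of $(g_{F_*},\varphi_*)$, and a flat factor. All factors have $q\geq0$ and $T\geq0$. At the limit of the points $p_\lambda$, at least one coordinate lies in $K$, where $q\geq\epsilon_0$ and $T\geq\epsilon_0\, g_Z$ for some $\epsilon_0>0$. By Lemma \ref{lem:additive} (iii), the product has $T\geq\epsilon_0$ in \emph{all} directions at that point.

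The actual limit differs from this product by the pullback of a symmetric form with constant coefficients of size $O(\delta_1)$. The product pairs that can occur have uniformly bounded geometry, with bounds that depend only on the local models. Hence, for $\delta_1$ small, the actual limit is a Riemannian metric with $T>0$. The convergence is smooth, so the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:insertion}]
The metric of Proposition \ref{prop:final} extends by \eqref{eq:thin} to a metric of positive Ricci curvature on $P(Y,N)$. It is unchanged near the closed hemisphere $u_1\leq0$, which is a standard disc. By Section \ref{sec:thin}, Corollary \ref{co:criterion} applies to the complement of the interior of this disc.
\end{proof}

\section{Proof of Theorem \ref{th:main} and its corollaries}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
The standard sphere has a core metric, given by a round cap smaller than a hemisphere. Since $\Theta_5=\Theta_6=0$, we may assume $m\geq7$. If $\Sigma\in\Theta_m^{core}$ and $y\in\pi_k^s$, then $\Sigma\cdot y\in\Theta^{core}_{m+k}$ by Proposition \ref{prop:class} and Theorem \ref{th:insertion}.

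For sums we take $n=m$, and let $Y'$ consist of two points. By the last statement of Proposition \ref{prop:tip}, the construction of Section \ref{sec:metric} allows us to insert different manifolds $\Sigma_1$ and $\Sigma_2$ at these points. The result is a core metric on $\Sigma_1\#\Sigma_2$. As $\Theta_m$ is finite, $\Theta_m^{core}$ is a subgroup.
\end{proof}

\begin{proof}[Proof of Corollary \ref{co:spectrum}]
Let $W$ be a wedge of sphere spectra, with one sphere of dimension $m$ for each element of $\Theta_m^{core}$, $m\geq 5$. Let $\varrho:\topo\to E$ be the map to the cofibre of the evident map $W\to\topo$. The kernel of $\varrho_*$ is the submodule generated by the $\Theta_m^{core}$. By Theorem \ref{th:main}, its part of degree $n\geq 5$ is $\Theta_n^{core}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{co:witten}]
The sphere $\Sigma$ bounds a plumbing of a linear $D^4$-bundle over $S^7$ with a linear $D^7$-bundle over $S^4$ \cite{frank}. The boundary of a plumbing of two linear disc bundles over spheres, with bases and fibres of dimension at least four, has a core metric \cite{reiser}. By Theorem \ref{th:main}, so does $\Sigma\cdot y$.

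We now work at the prime $3$, and write $*$ for the action of $\pi_*^s$ on the homotopy groups of a spectrum of units. The maps $\TopO\to\mathrm{G}/\mathrm{O}\leftarrow\mathrm{G}$ are infinite loop maps, and $\Sigma$ has the same image in $\pi_{10}(\mathrm{G}/\mathrm{O})$ as $\pm\beta_1$. Hence $\Sigma\cdot y$, with a suitable framing, represents $\pm\beta_1*y$. Put $\mathcal R=L_{K(2)}\tmf$ and $X=\mathit{gl}_1\mathcal R$. It remains to show that $\beta*y\neq0$ in $\pi_*X$, where the image $\beta$ of $\beta_1$ generates $\pi_{10}X=\pi_{10}\mathcal R=\Z/3$.

We use three facts. The map $X\to L_2X$ is an isomorphism on homotopy groups above degree $3$ \cite[Theorem 4.11]{ahr}. The Bousfield--Kuhn functor gives equivalences $L_{K(h)}X\simeq L_{K(h)}\mathcal R$ for $h=1,2$ \cite{rezk}. Finally, the rational and the $K(1)$-local homotopy groups of $\mathcal R$ lie in degrees divisible by four, and the torsion of $\pi_*\tmf$ injects into $\pi_*\mathcal R$; see \cite{bauer} for these groups.

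It follows that $\pi_{10}L_1X=0$ and that $\pi_{11}L_1\mathcal R$ is divisible. The chromatic fracture square gives an exact sequence
\[
\pi_{11}L_1\mathcal R\longrightarrow\pi_{10}L_2X\longrightarrow\pi_{10}\mathcal R\oplus\pi_{10}L_1X .
\]
Its first map is zero, because the middle group is finite. So the map of spectra $X\to L_{K(2)}X\simeq\mathcal R$ sends $\beta$ to $\pm\beta$. It therefore sends $\beta*y$ to $\pm\beta y$, which is non-zero by assumption.

For $j=1,2,3$ and $i\geq0$, the class $\beta^j\Delta^{3i}\in\pi_{10j+72i}\tmf$ lies in the Hurewicz image \cite{bs}, and its product with $\beta$ is non-zero \cite{bauer}. This gives the stated dimensions.
\end{proof}

\section*{Table of notation}
\addcontentsline{toc}{section}{Table of notation}

\begin{tabular}{@{}p{0.17\textwidth}p{0.78\textwidth}@{}}
$\Theta_n^{core}$ & Homotopy $n$-spheres with a core metric (Definition \ref{def:core})\\
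$c$, $d$ & The integers $m-2$ and $n-2$\\
$q$, $T$ & The additive curvature quantities \eqref{eq:qT}\\
$g_F$ & The metric $\dd r^2+F^2g_{S^{c-1}}$ on $\R^c$\\
$(F_*,\varphi_*)$ & The cone tip (Proposition \ref{prop:tip})\\
$(g_Z,\varphi_Z)$ & The positive pair on $Z=\R^m\#N$ (Proposition \ref{prop:tip})\\
$(F_\lambda,\varphi_\lambda,\psi)$ & The profiles (Proposition \ref{prop:profile})\\
$P(Y,N)$ & The connected sum with $N$ along a framed immersion $Y$ (Section \ref{sec:insertion})\\
$\mu$, $t$, $\ell$ & The scales of the profiles, of the 2-spheres and of the cores (Section \ref{sec:metric})
\end{tabular}

\end{document}
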